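\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\snc}{\mathrm{snc}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

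\title{Mirror symmetry reverses extremal transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morrison conjectured that mirror symmetry reverses extremal transitions of Calabi-Yau manifolds. We prove this for mirrors defined by counting holomorphic discs, in every dimension and for arbitrary singularities, whenever the transition reaches a large complex structure limit. The mirror family of the smoothing is a specialization of the mirror family of the resolution, given by multiplicities attached to divisors. For generalized and orbifolded conifolds we compute the leading terms of these multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

An extremal transition between Calabi-Yau manifolds consists of a birational contraction $X\to Z$ followed by a smoothing $Z\rightsquigarrow Y$. Since the work of Reid \cite{Reid}, transitions have been the main way to connect different Calabi-Yau families. Morrison \cite{Mo} conjectured that mirror symmetry reverses them. That is, the mirror of $Y$ should contract to a degenerate member of the mirror family of $X$.

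Morrison checked this for hypersurfaces given by nested reflexive polytopes. Classes of toric complete intersections were treated by Mavlyutov \cite{Ma} and Fredrickson \cite{Fr}, and double covers by Lee-Lian-Yau \cite{LLY}. Casta\~no-Bernard and Matessi \cite{CM} studied nodes in the Gross-Siebert program. Lau \cite{Lau} extended their construction to generalized and orbifolded conifolds on Schoen's threefold, using the local mirrors of Kanazawa-Lau \cite{KL}. There is parallel work on quantum cohomology \cite{LR,IX,MS,LWW}. All of these results depend on an explicit description of the singularities or of an ambient space.

In this paper we make no assumption on the singularities of $Z$ or on the dimension. Following Gross-Hacking-Keel \cite{GHK}, Gross-Siebert \cite{GS}, Keel-Yu \cite{KY} and Keel-White-Yu \cite{KWY}, we obtain the mirror of a degeneration from a ring with a basis $\theta_p$, indexed by the possible contact orders of a disc with the central fiber. Our structure constants are honest counts. The coefficient of $\theta_r$ in $\theta_p\theta_q$ is the number of ways in which a general small disc of contact order $r$ arises from discs with two colliding contact points of orders $p$ and $q$. This makes sense even when the general fiber is singular.

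\begin{theorem}[Mirror family]\label{thm:A}
Let $W$ be a maximal degeneration of Calabi-Yau varieties of dimension $n$ with canonical singularities. The disc counts define a commutative and associative graded ring. It determines a flat projective family, whose generic fiber is a normal Gorenstein variety of dimension $n$ with numerically trivial canonical class.
\end{theorem}

We call these the \emph{mirror family} and the \emph{mirror}. Since a mirror is attached to a degeneration, the transition has to be compatible with one. We say that $X\to Z\rightsquigarrow Y$ \emph{reaches a large complex structure limit} if it occurs in a family of the following kind. There are a smooth surface $S^\circ$, a smooth curve $T^\circ\subset S^\circ$, and a flat projective family over $S^\circ$ whose fibers off $T^\circ$ are smooth deformations of $Y$. Over $T^\circ$ it has a simultaneous projective crepant resolution $\cX^\circ\to\cZ^\circ$, with $X\to Z$ as a fiber. At some puncture of $T^\circ$, the monodromy on $H^n(X)$ has a Jordan block of size $n+1$.

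\begin{theorem}[Specialization]\label{thm:B}
Suppose that $X\to Z\rightsquigarrow Y$ reaches a large complex structure limit. Then there are maximal degenerations $\cX$ of $X$ and $\cY$ of $Y$, both over curves, with the following properties.
\begin{enumerate}
\item Both mirrors have trivial canonical sheaf, and $H^i(\cO)=0$ for $0<i<n$.
\item The mirror family of $\cX$ is defined over an irreducible base on which the parameters of the curves contracted by $X\to Z$ are no longer formal.
\item The whole mirror family of $\cY$ is obtained from this family by a substitution
\begin{equation}\label{eq:intro}
Q^\beta\longmapsto Q^{\bar\beta}\prod_E\mu_E^{\,E\cdot\beta}.
\end{equation}
Here $\beta\mapsto\bar\beta$ is a linear map on curve classes, $E$ runs over the horizontal prime divisors of $\cX$, and each $\mu_E$ is a series with non-negative integer coefficients.
\end{enumerate}
\end{theorem}

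The degeneration $\cY$ runs close to the locus of singular fibers, so its mirror plays the role of the contracted variety in Morrison's picture. The contraction itself appears when we move along the boundary of the moduli space of $Y$ to a corner.

\begin{theorem}[Reversed transition]\label{thm:C}
Let $\cY\to S$ be a degeneration of $Y$ with boundary divisors $S_1,\ldots,S_c$. Let $T\subset S$ be a smooth curve which meets the boundary transversally at one point, lying only on $S_1$. Suppose that $\cZ=\cY|_T$ is a maximal degeneration of $Z$ with a crepant resolution $\cX$, and that intersection with $\cZ$ identifies the strata of $\cY$ dominating $S_1$ with the strata of $\cZ$. Then the mirrors fit into a diagram
\[
\check Y\longrightarrow\check Z\rightsquigarrow\check X .
\]
The first arrow is a crepant birational morphism of normal projective varieties with trivial canonical sheaf, and $\check Z$ is a member of the mirror family of $\cX$.
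\end{theorem}

The reason behind these theorems is a dimension count. A disc in $Y$ may tend to a disc passing through the singularities of $Z$. Measured in codimension, this costs the discrepancy of a valuation, so only crepant divisors contribute. Hence the limits of discs in $Y$ are discs in $X$, and each crossing with a divisor $E$ carries a multiplicity $\mu_E$ which is independent of the rest of the disc. For orbi-conifolds the leading terms of the $\mu_E$ reproduce the polynomials in the local mirrors of \cite{KL}. For a curve of $A_1$ singularities they give the value $1/4$ which appears in \cite[Section 3.3]{Mo}.

Two limits of the results should be stated. First, the rings of \cite{GS,KWY} use virtual counts, which also see discs with spheres attached. For toric Calabi-Yau manifolds such spheres account for the mirror map \cite{CCLT}, and we expect that here too they only change the coordinates on the base. We do not prove this comparison, and all our statements concern the honest counts. Second, the mirrors may be singular, as Batyrev's hypersurfaces are. We do not address their crepant resolutions or their remaining Hodge numbers.

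The method borrows several ideas. Our model for spaces of discs is an analytic form of the theorem of Grinberg-Kazhdan \cite{GK} and Drinfeld \cite{Dr}. The relation between codimension and discrepancy comes from motivic integration \cite{DL,ELM}. Defining a product by colliding points is the fusion of Beilinson-Drinfeld \cite{BD}. Budur \cite{Bu} recently used loop spaces to construct mirrors of affine log Calabi-Yau varieties. The counterpart of Theorem \ref{thm:A} for virtual counts on smooth one-parameter degenerations is in \cite{KWY}.

Section \ref{sec:review} recalls what we need about degenerations, and Section \ref{sec:discs} sets up the local models. Theorem \ref{thm:A} is proved in Section \ref{sec:ring}. Section \ref{sec:trans} proves Theorems \ref{thm:B} and \ref{thm:C} and treats orbi-conifolds.

\section{A short review of minimal degenerations}\label{sec:review}

We work over $\C$. A \emph{Calabi-Yau variety} is a normal projective variety of dimension $n\geq2$ with canonical singularities, trivial canonical sheaf, and $H^i(\cO)=0$ for $0<i<n$.

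Let $S$ be a smooth affine variety with functions $t_1,\ldots,t_c$. We assume that their divisors $S_1,\ldots,S_c$ are smooth and have simple normal crossings (snc), and that all their intersections are non-empty and connected. Put $t=t_1\cdots t_c$ and $S_o=S_1\cap\dots\cap S_c$.

\begin{defn}\label{def:deg}
A \emph{degeneration} is a flat projective morphism $W\to S$, whose general fiber is a Calabi-Yau variety, with the following properties.
\begin{enumerate}
\item The divisor $D=\sum D_j$ of $t$ is reduced, and $(W,D)$ is dlt.
\item There is a rational volume form $\Omega$ on $W$ with divisor $-D$.
\item Every stratum of $D$ maps onto an intersection of some of the $S_i$, with irreducible general fiber.
\end{enumerate}
It is \emph{maximal} if some stratum is generically finite over $S_o$.
\end{defn}

A stratum is a component of an intersection of some of the $D_j$. When $S$ is a curve, (3) is automatic and $W$ is a minimal dlt model with reduced central fiber. We do not require $W$ to be $\Q$-factorial. We write $W^\snc$ for the open set where $(W,D)$ is snc, and $A(F)\in\Z_{\geq0}$ for the log discrepancy of a divisor $F$ with respect to $(W,D)$.

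The \emph{cone complex} $B$ has a cone $\sum_{j\in J}\R_{\geq0}v_j$ for each component of $\bigcap_{j\in J}D_j$. We set $\deg v_j=e_i\in\Z^c$ if $D_j$ lies over $S_i$. There are finitely many integral points $p\in B(\Z)$ of each degree. The \emph{face ring} $\C[B]$ has a basis $\theta_p$ for $p\in B(\Z)$. The product $\theta_p\theta_q$ is the sum of $\theta_{p+q}$ over the cones which contain $p$ and $q$ and have $p+q$ in their interior.

We use the following known facts.

\begin{prop}\label{prop:facts}
Let $W$ be a degeneration.
\begin{enumerate}
\item The strata are the log canonical centers, and they are normal. A divisor whose center misses $W^\snc$ has $A\geq1$. There is a log resolution obtained by blowing up centers over $W-W^\snc$ \cite[Theorems 4.16 and 10.45]{Ko}.
\item Let $W$ be maximal and let $V$ be a stratum over $S_o$. The general fiber of $V\to S_o$ is a dlt pair with trivial log canonical sheaf and a zero-dimensional stratum \cite[Theorems 4.19 and 4.40]{Ko}. Its dual complex, which is the link of the cone of $V$, is a rational homology sphere \cite{KX}.
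\item Let $S$ be a curve and let the general fiber be smooth. Then $W$ is maximal if and only if the monodromy on $H^n$ has a Jordan block of size $n+1$. In that case $B$ is the cone over a rational homology sphere \cite[Theorem 4.2.4]{NX}.
\item A $\Q$-factorial dlt pair with reduced boundary and Cartier log canonical divisor is snc along its one-dimensional strata \cite[Theorem 4.5]{NXY}.
\end{enumerate}
\end{prop}

We also use Stanley's theorem \cite{St}. If a simplicial cell complex and all its links are rational homology spheres, then its face ring is Gorenstein with $a$-invariant zero.

\section{Local models for spaces of discs}\label{sec:discs}

Let $\bD$ be the closed unit disc, with coordinate $z$. A \emph{disc} is a continuous map from $\bD$ which is holomorphic in the interior. To \emph{shrink} a disc is to restrict it to a smaller concentric disc. Let $\cA$ be the Banach algebra of discs in $\C$.

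\subsection{A finite-dimensional model}

Let $C_u\subset\C^K$ be a flat family of affine varieties of dimension $\nu$, where $u$ runs over a base $\Delta$ which is a smooth curve or a point. Let $\cM$ be the space of discs contained in fibers, with the uniform topology.

Let $f_0$ be a disc in $C_0$ which is not contained in the singular locus. Choose coordinates $(x,w)\in\C^\nu\times\C^{K-\nu}$, and $K-\nu$ equations $P$ of the family, such that $J=\det\partial_wP$ does not vanish identically on $f_0$. Let $\phi$ be a polynomial multiple of $J$ with the same property. We are free to make $\phi$ vanish on any closed subvariety not containing $f_0$.

After shrinking slightly, $\phi\circ f_0$ has no zero on $\partial\bD$. For $f$ near $f_0$, the function $\phi\circ f$ is a unit times a monic polynomial $g_f$ with roots in $\bD$, of fixed degree $e$. Fix $m\geq2$, and let $U\subset\cA^\nu$ be the space of polynomial maps of degree less than $me$. Put
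\[
M=\{f\in\cM\text{ near }f_0:\ x(f)\in x(f_0)+U\}.
\]

\begin{lemma}[Local model]\label{lem:model}\leavevmode
\begin{enumerate}
\item $M$ is an analytic germ in $\Delta\times U$. A neighborhood of $f_0$ in $\cM$ is homeomorphic to the product of $M$ and a ball in $\cA^\nu$. Along each ball, $u$, $g_f$ and $f\bmod g_f^{m-1}$ are constant.
\item \emph{(Factorization)} Let $M_i$ be the models for the restrictions of $f_0$ to small disjoint discs about the distinct roots of $g_{f_0}$. Restriction, followed by projection along the balls, identifies $M$ with the fiber product of the $M_i$ over $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equations $P=0$ define the family near the boundary values of $f_0$. By analytic continuation they define $\cM$ near $f_0$. The operator $\partial_wP$ on $\cA^{K-\nu}$ is injective with finite-dimensional cokernel. By the implicit function theorem, $w$ is a holomorphic function of $(u,x)$, and $\cM$ is cut out of $\Delta\times\cA^\nu$ by finitely many holomorphic equations. In particular $M$ is analytic, and $g$ extends holomorphically to all nearby $(u,x)$.

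Let $f=(x,w)\in\cM$ and $g=g_f$, and let $h\in\cA^\nu$ be small. We look for a disc of the form $f'=(x+g^mh,\,w+g^{m-1}h')$. Multiply the equation $P(f')=0$ by the adjugate of $\partial_wP$ and by $g/J\in\cA$, and divide by $g^m$. It becomes
\[
h'+(g/J)\,\mathrm{adj}(\partial_wP)\bigl(\partial_xP\cdot h+g^{m-2}\,O(|h|^2+|h'|^2)\bigr)=0 .
\]
This has a unique small solution $h'$, and then $g_{f'}=g$.

The map $(u,y,h)\mapsto(u,\,y+g_{u,y}^mh)$, with $y\in x(f_0)+U$, is a local isomorphism onto $\Delta\times\cA^\nu$ by Weierstrass division. We have just shown that it sends $M\times(\text{ball})$ into $\cM$. Conversely, given $f\in\cM$, write $x(f)=y+g_f^mh$ with $y\in x(f_0)+U$. The previous paragraph, applied to $-h$, shows that $y$ lies in $M$ and has the same polynomial $g_f$. This proves (1).

For (2) we construct the inverse map. Given $f_i\in M_i$ over the same $u$, there is a unique $x\in x(f_0)+U$ with $x\equiv x(f_i)\bmod g_{f_i}^m$ for all $i$. The second paragraph provides $w$ on each small disc. Outside them $J\circ f_0\neq0$, and the ordinary implicit function theorem provides $w$. These solutions agree on the circles, and they depend holomorphically on the $f_i$.
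\end{proof}

Consider a subset of $\cM$ defined by conditions on $u$ and on the vanishing orders of finitely many ideals, each containing a power of $\phi$. Marked points of $\bD$ may enter as parameters. For $m$ large, such a set is the product of a constructible set in the model and the ball. We call any set of this product form a \emph{cylinder}. Its closure, components and intersection multiplicities are taken in the model. Each argument below involves finitely many cylinders, and we choose $\phi$ and $m$ to suit all of them.

\subsection{Sheets}\label{sec:sheets}

Let $\Xi$ be a reduced analytic space of pure dimension, and let $\eps$ be a function which vanishes on no component. Let $G$ be a component of $\{\eps=0\}$, of multiplicity $N$. Over a general point $\gamma\in G$, the normalization of $\Xi$ is smooth and $\eps$ is a power of a coordinate on each branch. Therefore $\gamma$ has arbitrarily small neighborhoods in which, for small $\eps\ne0$, the fiber $\Xi_\eps$ consists of $N$ simply connected components, all tending to $\gamma$. We call them the \emph{sheets} at $\gamma$.

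This description of $N$ is topological, and it is unchanged by taking a product with a ball. So for cylinders, $N$ does not depend on the model. A constructible subset of $\{\eps\neq0\}$ of dimension less than $\dim\Xi$ does not accumulate at a general $\gamma$, and we may remove it without changing the sheets.

\subsection{Discs in the cone over a degeneration}\label{sec:cone}

Let $W$ be a degeneration and $L$ a sufficiently ample line bundle. Put $C=\Spec\bigoplus_jH^0(W,L^j)$ and $\nu=\dim W+1$. A disc in $C$ whose boundary avoids the vertex has the form $h\tilde\alpha$. Here $\tilde\alpha$ is a lift of a disc $\alpha$ in $W$ which avoids the vertex, and $h$ is a monic polynomial with roots in $\bD$. We call these roots \emph{base points}.

Base points record bubbling. Let $\gamma$ be a disc in $W$, small enough that a section $\sigma$ of $L$ has no zero on it, and let $\tilde\gamma$ be the lift with $\sigma=1$. We say that $f$ \emph{tends to $\gamma$ away from $0$} if it does so uniformly on compact subsets of $\bD-\{0\}$. In that case $f-\gamma$ defines a homology class $\beta$, and $\sigma\circ f$ has $d=L\cdot\beta$ zeros, all near $0$. Let $\tilde f$ be the lift on which $\sigma$ is the monic polynomial with these zeros. For fixed $d$, the maximum principle gives
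\[
f\to\gamma\text{ away from }0\iff\tilde f\to z^d\tilde\gamma\text{ uniformly}.
\]
Every disc without base points near $z^d\tilde\gamma$ is uniquely the product of such an $\tilde f$ and a unit close to $1$. Hence sheets of discs in $W$ can be counted in the cone, and their number does not depend on $L$. The same holds in families.

Fix a log resolution $\tilde W\to W$ as in Proposition \ref{prop:facts}(1). Let $F=\sum F_j$ be the union of the exceptional divisor and the strict transform of $D$. A \emph{contact point} of $h\tilde\alpha$ is a base point, or a point where the lift of $\alpha$ to $\tilde W$ meets $F$. Its \emph{discrepancy} is
\[
A(z_0)=\sum_jA(F_j)\operatorname{ord}_{z_0}\alpha^*F_j\ \geq0 .
\]
It vanishes exactly when $\alpha(z_0)\in W^\snc$.

We always make $\phi$ vanish on the vertex and over the image of $F$. Let $\omega=\Omega\wedge d\log\sigma$, a rational volume form on $C$ which does not depend on $\sigma$. The function $dx_1\wedge\dots\wedge dx_\nu/\omega$ is a unit on $\{\phi\neq0\}$. Let $\varpi$ be its winding number along $f|_{\partial\bD}$, which is constant near $f_0$. From now on, the \emph{dimension} of a cylinder means its dimension in the model minus $(\dim U-\varpi)$. This normalization is additive under factorization.

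\begin{lemma}[Dimension count]\label{lem:dim}
Fix distinct points $z_i$. At each of them fix the order of the base point and the intersection multiplicities with the $F_j$. The discs with exactly these contact data form a cylinder, which is a manifold of dimension $-\sum_iA(z_i)$.

At $z_i$, a general member passes through a general point of the corresponding stratum of $F$. Away from the $z_i$, it avoids any given subvariety of codimension two and crosses any given divisor transversally.
\end{lemma}

\begin{proof}
There is a relatively ample divisor supported on $F$. So each $F_j$ is a difference of two divisors cut out by ideals of $W$ which are supported on the image of $F$. This shows that the set is a cylinder, and that lifting to $\tilde W$ is continuous on it.

Let $\tilde C$ be the total space of $L^{-1}$ over $\tilde W$, and let $\tilde F$ be the union of the zero section and the preimage of $F$. The discs in $\tilde C$ form a Banach manifold \cite{Fo}. Those with the given contact data form a submanifold, whose tangent space consists of the sections of $f^*T_{\tilde C}(-\log\tilde F)$. These sections realize arbitrary jets at finitely many points, which gives the last assertion.

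The differential of $f\mapsto x(f)$ is induced by a map $f^*T_{\tilde C}(-\log\tilde F)\to\cO^\nu$. Its determinant is $dx_1\wedge\dots\wedge dx_\nu$, regarded as a logarithmic form. The logarithmic form $\omega$ has divisor $\sum A(F_j)F_j$. So the determinant has $\varpi+\sum A(z_i)$ zeros, and $x$ embeds our manifold in $\cA^\nu$ with this codimension.
\end{proof}

\section{Disc counts and the mirror family}\label{sec:ring}

\subsection{The structure constants}

Let $p=\sum p_jv_j$ be a non-zero integral point in the interior of a cone of $B$. A disc in $W^\snc$ has \emph{contact order $p$} at $a$ if it sends $a$ into the corresponding open stratum and meets each $D_j$ there with multiplicity $p_j$. It has \emph{type} $(p_1,\ldots,p_l)$ at $(a_1,\ldots,a_l)$ if it has these contact orders and meets $D$ nowhere else.

Let $G(r,d)$ be the set of discs $z^d\tilde\gamma$ with $\gamma$ of type $r$ at $0$. By Lemma \ref{lem:dim} it is a manifold of dimension $0$. Classes of discs are taken in the lattice $N(W)$, the quotient of $H_2(W^\snc,\Z)$ by the classes orthogonal to all Weil divisors.

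\begin{lemma}[Collision]\label{lem:collision}
Let $\Xi$ be the closure of the set of pairs $(a,f)$, where the $a_i$ are distinct and $f$ is a lift of a disc of type $(p_1,\ldots,p_l)$ at $a$. Every fiber $\Xi_a$ has pure dimension $0$. Near each $a_i$, a general member of a component of $\Xi_a$ is a general member of some $G(r,d)$ centered at $a_i$. Elsewhere it has no contact points.
\end{lemma}

\begin{proof}
The general fiber has dimension $0$, so a component $\Gamma$ of $\Xi_a$ has dimension at least $0$. Near a general $f\in\Gamma$, the roots of $g_f$ do not split along $\Gamma$. Apply factorization at $f$. Then $\Xi$ is a product with one factor for each root, and $\Gamma$ is a product of components $\Gamma_i$.

If the root is not a marked point, the factor does not depend on $a$. It is the closure of the set of discs without contact points, and has dimension $0$. If the root is a marked point $a_i$, it cannot move along $\Gamma$, because $t\circ f$ vanishes at $a_i$. It is then the only contact point in this factor, and $\dim\Gamma_i\leq-A(a_i)\leq0$ by Lemma \ref{lem:dim}. All the inequalities must be equalities, and the lemma follows.
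\end{proof}

\begin{defn}
For non-zero $p,q,r\in B(\Z)$ and $\beta\in N(W)$, take a general small disc $\gamma$ of type $r$ at $0$. Consider the discs of type $(p,q)$ at $(0,\eps)$ and of class $\beta$ which tend to $\gamma$ away from $0$. We define $N_{pq}^r(\beta)$ to be their number of sheets as $\eps\to0$.
\end{defn}

By Sections \ref{sec:sheets} and \ref{sec:cone}, this is the multiplicity of $G(r,L\cdot\beta)$ in the divisor of $\eps$ on the branches of class $\beta$. It is attached to an irreducible germ of $G(r,L\cdot\beta)$, so it is locally constant. By factorization it does not change when $\gamma$ is shrunk. Strata are connected, so after shrinking any two discs of type $r$ are joined by a path of such discs. Hence $N_{pq}^r(\beta)$ does not depend on $\gamma$.

Counting the zeros of the $t_i$ shows that $N_{pq}^r(\beta)=0$ unless $\deg r=\deg p+\deg q$. An analytic germ has finitely many branches, so only finitely many $\beta$ with given $L\cdot\beta$ contribute.

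Choose Weil divisors $H_1=L,H_2,\ldots,H_\rho$, and put
\[
\Lambda=\C[Q_2^{\pm1},\ldots,Q_\rho^{\pm1}][[Q_1]],\qquad Q^\beta=\prod_iQ_i^{H_i\cdot\beta}.
\]
Any such list is allowed. We obtain the \emph{whole} mirror family when the $H_i$ span the dual of $N(W)_\Q$. Let $R(W)$ be the free $\Lambda$-module with basis $\theta_p$, $p\in B(\Z)$. We set $\theta_0=1$ and
\[
\theta_p\theta_q=\sum_{r,\beta}N_{pq}^r(\beta)\,Q^\beta\,\theta_r .
\]

\begin{theorem}[Mirror ring]\label{thm:ring}
$R(W)$ is a commutative and associative $\Z^c$-graded $\Lambda$-algebra. Modulo $Q_1$ it is the face ring of $B$ over $\Lambda/Q_1$. It is finite over the subalgebra generated by the $\theta_{v_j}$.
\end{theorem}

\begin{proof}
Work near $z^d\tilde\gamma$, and keep only the branches of $\Xi$ of class $\beta$. By Lemma \ref{lem:collision}, $\Xi$ meets $\{a=0\}$ properly. The intersection cycle can be computed by restricting first to any linear subspace of the parameters \cite{Dra}. For two points, restricting to $a_1=0$ or to $a_2=0$ gives $N_{pq}^r(\beta)=N_{qp}^r(\beta)$.

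For three points, restrict first to the line $a_1=a_2=0$. Every component of the resulting cycle dominates this line. Its general member is $z^{d'}\tilde\alpha$, where $\alpha$ has some type $(s,p_3)$ at $(0,a_3)$ and some class $\beta''$. By factorization, the discs of this form occur with multiplicity exactly $N_{p_1p_2}^s(\beta-\beta'')$. Now let $a_3\to0$. The coefficient of $G(r,d)$ is
\[
\sum_s\sum_{\beta'+\beta''=\beta}N_{p_1p_2}^s(\beta')\,N_{sp_3}^r(\beta'').
\]
The intersection cycle is symmetric in $p_1,p_2,p_3$, so the product is associative.

If $L\cdot\beta=0$, the discs are uniformly close to $\gamma$ and $\beta=0$. In local coordinates with $D_j=\{y_j=0\}$, they are given by $y_j=z^{p_j}(z-\eps)^{q_j}\cdot(\text{unit})$. There is one sheet if $r=p+q$ in the cone of $r$, and none otherwise. This is the product of the face ring. The last assertion holds for the face ring, and it lifts by Nakayama's lemma in each degree.
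\end{proof}

\subsection{The generic fiber}

The \emph{mirror family} of $W$ is the flat projective family
\[
\Proj\bigoplus_{j\geq0}R(W)_{(j,\ldots,j)}\longrightarrow\Spec\Lambda,
\]
and the \emph{mirror} is its generic fiber. The next statement completes the proof of Theorem \ref{thm:A}.

\begin{theorem}\label{thm:normal}
If $W$ is maximal, its mirror is geometrically integral, normal and Gorenstein of dimension $n$, with numerically trivial canonical class. If moreover $c=1$ and $B$ is the cone over a rational homology sphere, then the canonical sheaf is trivial and $H^i(\cO)=0$ for $0<i<n$.
\end{theorem}

\begin{proof}
We work over the discrete valuation ring $\Lambda_{(Q_1)}$. The special fiber is the quotient of an open subset of the spectrum of the face ring by a free torus action. It is a reduced union of products of projective spaces, and its strata correspond to the strata of $D$ over $S_o$. Transversally to each stratum it is the spectrum of the face ring of a link. By Proposition \ref{prop:facts}(2) and Stanley's theorem, it is Gorenstein of dimension $n$. It is connected because the fibers of $W\to S$ are. The double locus on each component is the whole toric boundary, so the dualizing sheaf is trivial on each component.

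It follows that the generic fiber is Gorenstein and geometrically connected, with numerically trivial canonical class. In the last case of the theorem, the face ring is Gorenstein with $a$-invariant zero. The same then holds for $R(W)$ over the generic point, which gives the last assertion.

It remains to prove regularity in codimension one. It is enough to show that the family smooths the node at the generic point of each double stratum. Such a stratum corresponds to a cone $\tau$ which is a facet of two maximal cones $\sigma_\pm$, with extra rays $v_\pm$. Let $V\subset D$ be the stratum of $\tau$. The general fiber $\Gamma$ of $V\to S_o$ is $\bP^1$ with two special points. Put
\[
\ell=L\cdot\Gamma,\qquad p=\kappa\sum_{v_j\in\tau}v_j+v_+,\qquad q=\kappa\sum_{v_j\in\tau}v_j+v_-,
\]
where $\kappa$ is large.

\emph{Every term of $\theta_p\theta_q$ has $L\cdot\beta\geq\ell$.} Suppose that a term has $L\cdot\beta\leq\ell$. By Gromov compactness, the discs converge to the union of $\gamma$ and a tree of rational curves carrying both marked points. Consider the chain which joins the marked points in this tree. Suppose that one of its components does not map into $V$.

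Choose $m_0$, independent of $\kappa$, such that $I_V\otimes L^{m_0}$ is generated by sections. Take a section which does not vanish identically on that component. On the component, draw a small circle around the node leading to $\gamma$. The part of an approximating disc beyond this circle contains a marked point, where the section vanishes to order at least $\kappa$. But this part, together with the small disc around the node, forms a cycle of degree at most $\ell$. So $\kappa\leq m_0\ell$, a contradiction. Thus the chain maps into a general fiber $\Gamma$ of $V$ and joins its two special points. It covers $\Gamma$, which proves the claim.

\emph{Some term has $L\cdot\beta=\ell$ and $r$ in the interior of $\tau$.} Pass to a small $\Q$-factorialization of $W$. Proposition \ref{prop:facts}(4), applied over a general slice transversal to $S_o$, shows that it is snc along $\Gamma$. The bundle $T(-\log D)|_\Gamma$ is an iterated extension of trivial line bundles on $\bP^1$, so it is trivial.

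Put $r=\sum_{v_j\in\tau}r_jv_j$ with $r_j=2\kappa-D_j\cdot\Gamma$. Let $\gamma$ be a general small disc of type $r$, with $\gamma(0)\in\Gamma$. Choose a coordinate $\zeta$ on $\Gamma$ which is $0$ and $1$ at the special points and $\infty$ at $\gamma(0)$. We glue $\Gamma$ to $\gamma$ by setting $z=\eps\zeta$. Fix a large radius $b$. On the cap $|\zeta|\leq2b$ and on the neck $b|\eps|\leq|z|\leq1$, use charts $y$ and $y'$ adapted to $D$. We look for a map with the required contacts at $\zeta=0,1$, such that for $v_j\in\tau$
\[
y_j=\eps^{r_j}\zeta^\kappa(\zeta-1)^\kappa\cdot(\text{unit}),\qquad y_j'=z^{r_j}\cdot(\text{unit}).
\]
On the neck, the logarithms of the units and the remaining coordinates differ from those of $\gamma$ by functions of $1/\zeta$ vanishing at $\infty$. After division by $\eps^{r_j}$, the matching equations on the overlap are holomorphic at $\eps=0$. They have a solution there, by the choice of $r_j$. Their linearization is the \v{C}ech differential of $T(-\log D)|_\Gamma\otimes\cO(-1)$, which is bijective. The implicit function theorem gives discs of type $(p,q)$ and degree $\ell$ tending to $\gamma$. By Lemma \ref{lem:dim} we can perturb them into $W^\snc$. This proves the second claim.

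Divide $\theta_p$ and $\theta_q$ by elements $\theta_s$ of the same degrees, with $s$ in the interior of $\tau$. This gives functions $\xi,\eta$ which generate the maximal ideal of the node. The $\theta_r$ with $r\in\tau$ restrict to distinct monomials on the double stratum, and the other $\theta_r$ vanish on it. Since the counts are non-negative, the two claims give $\xi\eta=Q_1^\ell\cdot(\text{unit})$. So the family is normal at this point. The generic fiber is therefore normal, and being geometrically connected it is geometrically integral.
\end{proof}

\section{Extremal transitions and their mirrors}\label{sec:trans}

\subsection{General formulation}

\begin{defn}\label{def:family}
A \emph{family of degenerations} over a smooth pointed curve $(\Delta,0)$ consists of a smooth affine morphism $\cS\to\Delta$, a flat projective morphism $\cW\to\cS$, functions $t_i$ on $\cS$, and a relative volume form, which make every fiber $W_u\to S_u$ a degeneration. We require the boundary to be relatively snc at the generic point of each stratum of $W_0$, and we require this to identify the cone complexes of all the $W_u$.
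\end{defn}

A \emph{crepant resolution} of $W_0$ is a birational morphism $\pi:\cX\to W_0$ of degenerations such that $\cX-D$ is smooth. A component of the boundary of $\cX$ has $A=0$, and $t$ has order one along it, so it is a component of the boundary of $W_0$. Hence the exceptional divisors $E_i$ of $\pi$ are exactly the exceptional divisors over $W_0-D$ with $A=1$. It follows that $\pi$ is an isomorphism over $W_0^\snc$, and that $\cX$ and $W_0$ have the same cone complex. The $E_i$ also appear on the log resolution $\tilde W_0$.

Let $L$ be sufficiently ample on $\cW$. We use the same letter for its pull-back to $\cX$, which is no longer ample. Let $\Lambda^+$ be the ring of series
\[
\sum_{\beta\in N(\cX)}a_\beta Q^\beta,\qquad L\cdot\beta\geq0,\quad E_i\cdot\beta\geq0\text{ for all }i,
\]
which have finitely many terms for each value of $L\cdot\beta$. It is a Noetherian domain. In each degree its elements depend polynomially on the parameters of the contracted curves.

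Let $H_1$ be a general member of $|L|$, and let $H_2,\ldots,H_\rho$ be Weil divisors on $\cW$ not containing $W_0$. Their restrictions define $\Lambda$ and $R(W_u)$. Let $H_i'\subset\cX$ be the strict transform of $H_i|_{W_0}$, so that $H_1'=\pi^*H_1$. For $\beta\in N(\cX)$ put $Q^{\bar\beta}=\prod_iQ_i^{H_i'\cdot\beta}$.

\begin{theorem}\label{thm:spec}
Let $\cW$ be a family of degenerations and $\cX\to W_0$ a crepant resolution.
\begin{enumerate}
\item The structure constants of $\cX$ lie in $\Lambda^+$. They define a finitely generated $\Lambda^+$-algebra $R^+(\cX)$.
\item For each prime divisor $E\not\subset D$ of $\cX$, there is a series $\mu_E\in\Lambda$ with non-negative integer coefficients. We have $\mu_E\equiv1\bmod Q_1$ if $E$ is not exceptional, and modulo any power of $Q_1$ almost all $\mu_E$ equal $1$.
\item Let $\psi:\Lambda^+\to\Lambda$ be the homomorphism given by \eqref{eq:intro}. For very general $u$ there is an isomorphism of graded $\Lambda$-algebras
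\[
R(W_u)\cong R^+(\cX)\otimes_{\Lambda^+,\psi}\Lambda .
\]
\end{enumerate}
\end{theorem}

The ring $\Lambda^+$ and the coefficient ring of the whole mirror family of $\cX$ are both domains containing the ring generated by the structure constants. So, up to field extension, the generic fiber of the family defined by $R^+(\cX)$ is the mirror of $\cX$.

\begin{proof}
Fix non-zero $p,q,r$, an integer $d$, and a general small disc $\gamma$ of type $r$ in $W_0$. We work near $z^d\tilde\gamma$ in the family of cones over the $W_u$.

\emph{Step 1. Discs in $\cX$, seen in the cone over $W_0$.} Let $\Sigma_d\subset W_0$ be the union of the rational curves of degree at most $d$ in the fibers of $W_0\to S_0$. It is closed. It is a proper subset, because a Calabi-Yau variety is not uniruled. Let $\cE$ be the finite set which consists of the $E_i$ and the strict transforms of the divisorial components of $\Sigma_d$ not in $D$. We make $\phi$ vanish over $\Sigma_d$, and we shrink $\gamma$ so that it meets the members of $\cE$ at most at $0$.

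Write $p(E)$ for the order of $E$ along a general disc at a point of contact order $p$. Note that $p(E_i)=0$. Call a disc of type $(p,q)$ in $\cX$ \emph{transverse} if it lies in the open set where $\cX$ and $\tilde W_0$ are isomorphic, has these general orders at the marked points for all $E\in\cE$, and elsewhere crosses $\bigcup\cE$ transversally at smooth points. By Lemma \ref{lem:dim} for $\cX$, the other discs form a set of smaller dimension. So all the sheets counted by the structure constants of $\cX$ consist of transverse discs.

Since $\pi$ is an isomorphism near $\gamma$, we may count these sheets in the cone over $W_0$. There the transverse discs form a cylinder. It has finitely many branches, and the class in $N(\cX)$ is constant on each. So finitely many $\beta$ with $L\cdot\beta=d$ contribute. For $d=0$ the discs are uniformly close to $\gamma$, and we get the face ring again. The number of crossings with $E$ away from the marked points is
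\begin{equation}\label{eq:cross}
n_E=E\cdot\beta+r(E)-p(E)-q(E).
\end{equation}
In particular $E_i\cdot\beta\geq0$. This proves (1).

\emph{Step 2. Local limits as $u\to0$.} Consider the discs without contact points in the fibers over $u\neq0$. Let $\Gamma$ be a component of their limit at $u=0$, so that $\dim\Gamma=0$. By factorization at a general point of $\Gamma$, it is enough to treat the case where $g_f$ has a single root $z_0$ for all $f\in\Gamma$. This root may move. Write $f=(z-z_0)^{d'}\tilde\alpha$. By Hurwitz's theorem $t\circ f$ has no zero, so $\alpha$ avoids $D$.

If $z_0$ is not a contact point, the family is smooth along $f$ and $\Gamma$ has multiplicity one. Otherwise Lemma \ref{lem:dim} gives $0=\dim\Gamma\leq1-A(z_0)$, and there are two cases.

Suppose that $A(z_0)=1$. Then $\alpha$ crosses one of the $E_i$ transversally at $z_0$. By dimension, $\Gamma$ contains an open subset of the set of all such discs with a base point of order $d'$.

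Suppose that $A(z_0)=0$. Then $\alpha$ lies in $W_0^\snc-D$ and $d'>0$. Such discs form a manifold of dimension $1$, in which $\Gamma$ is a hypersurface. By Gromov compactness a rational curve bubbles off at $z_0$, so $\alpha(z_0)\in\Sigma_{d'}$. The map $f\mapsto\alpha(z_0)$ is a submersion on this manifold. Hence $\Gamma$ is locally the preimage of a divisorial component $E$ of $\Sigma_{d'}$.

In both cases $\Gamma$ is locally the closure of
\[
G(E,d')=\{(z-z_0)^{d'}\tilde\alpha:\ \alpha\text{ crosses }E\subset\cX\text{ transversally at }z_0\}.
\]
Give a disc $f$ in $W_u$ which is close to $\alpha$ away from $z_0$ the \emph{weight}
\begin{equation}\label{eq:weight}
\prod_iQ_i^{H_i\cdot f-H_i'\cdot\alpha}.
\end{equation}
The exponent of $Q_1$ is $d'$. We define $\mu_E$ to be the sum, over all $d'\geq0$, of the weights of the sheets at a general point of $G(E,d')$ as $u\to0$. Since $E$ is irreducible, this does not depend on $\alpha$, just as for the structure constants. If $E$ is not exceptional, the term $d'=0$ is $1$, and the term $d'>0$ vanishes unless $\pi(E)\subset\Sigma_{d'}$. This proves (2).

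Next consider the discs of type $p$ at $0$ in the fibers over $u\neq0$. Their limit has one further factor, whose root is fixed at $0$. As in Lemma \ref{lem:collision}, the components of this factor are of the form $G(s,d')$. Let $b_p^s\in\Lambda$ be the sum over $d'$ of the weights of the corresponding sheets. It vanishes unless $\deg s=\deg p$. The family is relatively snc along a general small disc of type $s$, so
\begin{equation}\label{eq:tri}
b_p^s\equiv\delta_p^s\bmod Q_1 .
\end{equation}

\emph{Step 3. Exchanging two limits.} Let $\Xi$ be the closure of the set of lifts of discs of type $(p,q)$ at $(0,\eps)$ in $W_u$, where $\eps u\neq0$. It has dimension $2$. We regard it as a cycle in which each branch carries the weight of its class relative to $\gamma$.

Apply factorization at a general point of a component of $\Xi\cap\{\eps=u=0\}$. The factor at $z=0$ has a single fixed contact point, so its dimension is at most $0$. The other factors are those of Step 2, and have dimension $0$. Thus the intersection is proper, and we can compute the coefficient of $G(r,d)$ in either order. Below we sum the results over $d$.

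First set $\eps=0$. Every component of $\Xi\cap\{\eps=0\}$ dominates $\Delta$. By the proof of Lemma \ref{lem:collision}, it is the closure of a family of sets $G(s,d')$ in the fibers over $u\neq0$. Its multiplicities are the structure constants of $W_u$, for $u$ outside a countable set. Write $N_{pq}^s(W_u)\in\Lambda$ for the coefficient of $\theta_s$ in $\theta_p\theta_q$. Letting $u\to0$ gives
\begin{equation}\label{eq:first}
\sum_sN_{pq}^s(W_u)\,b_s^r .
\end{equation}

Now set $u=0$ first. Every component of $\Xi\cap\{u=0\}$ dominates the $\eps$-line. By Step 2 its general member is $h\tilde\alpha$. Here $\alpha$ is a transverse disc in $\cX$ of some type $(p',q')$ and some class $\beta$, and the roots of $h$ lie at the marked points and at the crossings with $\bigcup\cE$. By factorization, every such pair $(\alpha,h)$ occurs with multiplicity equal to the product of the local multiplicities. Its weight is $Q^{\bar\beta}$ times the product of the local weights \eqref{eq:weight}.

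Let $\eps\to0$. The disc $h\tilde\alpha$ tends to $z^d\tilde\gamma$ exactly when $\alpha$ tends to $\gamma$ away from $0$ and $\deg h+L\cdot\beta=d$. Each sheet of discs $\alpha$ is simply connected, so its crossing points can be labeled consistently. Each choice of the orders of $h$ at the marked points and crossings then gives one sheet of discs $h\tilde\alpha$. Summing over these choices, we get
\begin{equation}\label{eq:second}
\sum_{p',q'}b_p^{p'}b_q^{q'}\sum_\beta N_{p'q'}^r(\cX;\beta)\,Q^{\bar\beta}\prod_E\mu_E^{\,n_E},
\end{equation}
where $n_E$ is given by \eqref{eq:cross} for $(p',q')$. Hence \eqref{eq:first} equals \eqref{eq:second}.

\emph{Step 4. The isomorphism.} Put $\lambda_p=\prod_E\mu_E^{p(E)}$. Exceptional divisors do not contribute, so $\lambda_p\equiv1\bmod Q_1$. By \eqref{eq:cross},
\[
Q^{\bar\beta}\prod_E\mu_E^{\,n_E}=\psi(Q^\beta)\,\frac{\lambda_r}{\lambda_{p'}\lambda_{q'}} .
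\]
The equality of \eqref{eq:first} and \eqref{eq:second} therefore says that
\[
\theta_p\longmapsto\sum_sb_p^s\,\lambda_s^{-1}\,\theta_s
\]
defines a ring homomorphism $R(W_u)\to R^+(\cX)\otimes\Lambda$. By \eqref{eq:tri} it is bijective in each degree.
\end{proof}

\subsection{Construction of the degenerations}

\begin{prop}\label{prop:exist}
Suppose that $X\to Z\rightsquigarrow Y$ reaches a large complex structure limit. After a finite base change, there is a family $\cW$ of maximal degenerations over curves with the following properties. The fiber $W_0$ extends $\cZ^\circ$ and has a crepant resolution extending $\cX^\circ$. For $u\neq0$, the general fiber of $W_u$ is a smooth deformation of $Y$.
\end{prop}

\begin{proof}
Let $T=T^\circ\cup\{o\}$, where $o$ is the given puncture. We shrink $T$ around $o$ freely. We may also extract a root of a local parameter at $o$, since this cover extends to a neighborhood in $S^\circ$ of the generic point of $T^\circ$. Let $L$ be a sufficiently high power of the polarization.

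We first construct $W_0$. Take a resolution of $\cZ^\circ$ and an effective divisor $E$ on it, with snc support, such that $L-E$ is ample. By semistable reduction \cite{KKMS}, we may extend it to a projective snc model $\cX_1$ with reduced central fiber, on which $E$ and the central fiber have normal crossings. A multiple of $L-E$ extends to an ample divisor on $\cX_1$. So a multiple of $L$ extends to a divisor $H$ whose sections embed the complement of $E$. This complement contains the generic points of all strata of the central fiber.

Run a minimal model program over $T$. By \cite{HX} it ends with a degeneration $\cX_2$. The map $\cX_1\dashrightarrow\cX_2$ is an isomorphism at the generic points of the strata of $\cX_2$. Put
\[
\cZ=\Proj\bigoplus_jH^0(\cX_2,jH).
\]
This ring is finitely generated by \cite{BCHM}, and $\cX_2\dashrightarrow\cZ$ is a birational contraction. The generic fiber of $\cX_2$ is isomorphic in codimension one to that of $\cX^\circ$, so $\cZ$ extends $\cZ^\circ$. The central fiber of $\cZ$ is reduced, and $\cZ$ has the same volume form and log discrepancies as $\cX_2$. By the choice of $H$, the contraction is an isomorphism at the generic points of the strata. Hence $\cZ$ is dlt, and it is a degeneration.

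Next resolve a projective closure of $\cX^\circ$ over $\cZ$, without changing $\cX^\circ$. A minimal model over $\cZ$ \cite{BCHM} is a crepant resolution $\cX\to\cZ$ extending $\cX^\circ$. Both are maximal by Proposition \ref{prop:facts}(3).

Embed $\cZ$ in a projective space over $T$ by a multiple of $H$. Extend the embedding to the given family near the generic point of $T$. This defines a rational map from a compactification of $S^\circ$ to a Hilbert scheme. Blow up points until it is a morphism. Then blow up the point $o$ on the strict transform of $T$ several more times. Near $o$ we obtain coordinates $(t,u)$ such that $T=\{u=0\}$, the fibers are smooth for $tu\neq0$, and the morphism is constant on $\{t=0\}$.

Let $\cS$ be a small affine neighborhood of $o$, mapped to the $u$-line, and let $\cW\to\cS$ be the pull-back of the universal family. Then $W_0=\cZ$, and the boundary of $\cW$ is the product of $D$ with the $u$-line. In particular it is relatively snc at the generic points of the strata. The relative dualizing sheaf is invertible near the fiber over $o$, because $\cZ$ is Gorenstein. It is trivial on that fiber and on the general fiber, and has one section on each. By cohomology and base change it is trivial after shrinking $\cS$.

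Let $\mathfrak a$ be the ideal of the closed subset of the boundary where the family is not relatively snc. The triple $(W_0,D,\mathfrak a^\delta)$ is log canonical for small $\delta>0$. By inversion of adjunction \cite[Theorem 4.9]{Ko}, the same holds on $W_u$ for $u$ near $0$. So $W_u$ is dlt, and $\cW$ is a family of degenerations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\cW$ and $\cX$ from Proposition \ref{prop:exist}, and put $\cY=W_u$ for very general $u$. After a finite base change of $\Delta$, we can choose the $H_i$ on $\cW$ so that they span the dual of $N(\cY)_\Q$. Part (1) follows from Proposition \ref{prop:facts}(3) and Theorem \ref{thm:normal}. Parts (2) and (3) follow from Theorem \ref{thm:spec} by taking $\Proj$.
\end{proof}

\subsection{The contraction}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $S'$ be a small affine neighborhood of the point $T\cap S_1$, and put $\cY'=\cY|_{S'}$. It is a maximal degeneration with one boundary divisor and the same cone complex as $\cX$. Structure constants are computed at general discs, so
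\[
R(\cY')=\bigoplus_{j\geq0}R(\cY)_{(j,0,\ldots,0)} .
\]
Let $\check Z$ be the mirror of $\cY'$. By Theorem \ref{thm:normal} it is a normal variety with trivial canonical sheaf.

We may assume that $T\cap S'$ is cut out by independent functions $w_1,\ldots,w_l$. Deform $S'$ to the normal bundle of $T$, by taking $\cS=\Spec\cO(S')[u,w_1/u,\ldots,w_l/u]$, and pull $\cY'$ back to $\cS$. By the assumption on strata this is a family of degenerations. Its fibers are $\cY'$ for $u\neq0$ and $\cZ\times\C^l$ for $u=0$. The latter has the crepant resolution $\cX\times\C^l$. This has the same structure constants as $\cX$, since its spaces of discs are products with $\cA^l$. By Theorem \ref{thm:spec}, $\check Z$ is a member of the mirror family of $\cX$.

Let $\sigma$ be a maximal cone for $\cY'$. Its stratum $V\subset\cY$ is birational to $S_1$, so $V\to S_1$ has non-empty connected fibers. The preimage of $S_o$ in $V$ is a union of strata of dimension $\dim S_o$, each mapping onto $S_o$. These strata are minimal, hence disjoint, and so there is exactly one. Its cone $\tilde\sigma$ is spanned by $\sigma$ and one ray of each degree $e_2,\ldots,e_c$. In particular $\cY$ is maximal. By Theorem \ref{thm:normal}, its mirror $\check Y$ is a normal variety with numerically trivial canonical class.

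By Theorem \ref{thm:ring}, the elements $\theta_{v_j}$ of degree $e_1$ have no common zero on the mirror family of $\cY$. So the inclusion $R(\cY')\subset R(\cY)$ induces a projective morphism of mirror families, which we consider over $\Lambda_{(Q_1)}$. On the special fibers, the preimage of the open torus of $\sigma$ is the open torus of $\tilde\sigma$, and it maps isomorphically. By flatness and Nakayama's lemma, the morphism is an isomorphism near the generic point of this torus. Thus $\check Y\to\check Z$ is birational.

Its relative canonical divisor is exceptional and numerically trivial, so it vanishes by the negativity lemma. Hence the morphism is crepant and $\check Y$ has trivial canonical sheaf.
\end{proof}

\subsection{Orbi-conifolds}

Let $\mu_E^0$ be the value of $\mu_E$ at $Q_1=0$ and $Q_2=\dots=Q_\rho=1$. It counts the sheets of discs in the smoothing which are uniformly close to a disc crossing $E$. So it depends only on the local form of the smoothing. We compute it for the singularities of \cite{KL,Lau}, namely
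\[
G_{k,l}=\{xy=v^kw^l\},\qquad O_{k,l}=\{x_1y_1=v^k,\ x_2y_2=v^l\}.
\]
Both are toric. The toric divisors of a crepant resolution correspond to the lattice points $(i,j)$ of a polygon. For $G_{k,l}$ it is the trapezoid with vertices $(0,0),(k,0),(0,1),(l,1)$, and for $O_{k,l}$ it is the rectangle $[0,k]\times[0,l]$.

\begin{prop}
Suppose that a family of degenerations is locally a smoothing of $G_{k,l}$ or $O_{k,l}$, times the base, obtained by perturbing the right-hand sides as functions of $(v,w)$, respectively $v$. Then $\sum\mu^0_{(i,j)}\xi^i\eta^j$ equals
\[
(1+\xi)^k+\eta(1+\xi)^l\quad\text{for }G_{k,l},\qquad(1+\xi)^k(1+\eta)^l\quad\text{for }O_{k,l}.
\]
\end{prop}

\begin{proof}
Write the smoothing of $G_{k,l}$ as $xy=h_u(v,w)$. On a disc crossing the divisor $(i,0)$, the functions $(x,y,v,w)$ have orders $(i,k-i,1,0)$. A nearby disc is given by a perturbation of $v$, $w$ and the base coordinates, together with a factorization of $h_u$ along it. This function has $k$ zeros, which are simple for a general perturbation and $u\neq0$. Up to a unit close to $1$, a factorization is a choice of $i$ of these zeros. For $u=0$ the choice is unique. So the multiplicity is the degree $\binom ki$ of this finite cover. In the same way the divisor $(i,1)$ has multiplicity $\binom li$.

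On a disc crossing the divisor $(i,j)$ of $O_{k,l}$, the functions $(x_1,y_1,x_2,y_2,v)$ have orders $(i,k-i,j,l-j,1)$. The two factorizations are independent, which gives $\binom ki\binom lj$.
\end{proof}

Thus a smoothing of $O_{k,l}$ produces the polynomial $(1+\xi)^k(1+\eta)^l$, which defines $G_{k,l}$ in \cite{KL}. A smoothing of $G_{k,l}$ produces the two polynomials $(1+\xi)^k$ and $(1+\xi)^l$, which define $O_{k,l}$. By Theorem \ref{thm:spec}, the same coefficients locate the transition, to leading order, in the mirror family of a compact orbi-conifold.

\begin{remark}
Suppose that the $H_i'$ are pull-backs of Cartier divisors. For a small contraction there are no exceptional divisors, and \eqref{eq:intro} sends each contracted class to $1$ modulo $Q_1$. For a curve of $A_1$ singularities we have $\mu_E^0=2$, and the ruling $\beta$ of $E$ has $E\cdot\beta=-2$. So $Q^\beta$ goes to $1/4$ modulo $Q_1$. This agrees with the location of the mirror transition for the octic in $\bP(1,1,2,2,2)$ described in \cite[Section 3.3]{Mo}.
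\end{remark}

\begin{thebibliography}{KKMS}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}, Amer. Math. Soc., 2004.

\bibitem[Bu]{Bu} N. Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

\bibitem[CCLT]{CCLT} K. Chan, C.-H. Cho, S.-C. Lau and H.-H. Tseng, \emph{Gross fibrations, SYZ mirror symmetry, and open Gromov-Witten invariants for toric Calabi-Yau orbifolds}, J. Differential Geom. \textbf{103} (2016).

\bibitem[CM]{CM} R. Casta\~no-Bernard and D. Matessi, \emph{Conifold transitions via affine geometry and mirror symmetry}, Geom. Topol. \textbf{18} (2014).

\bibitem[DL]{DL} J. Denef and F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999).

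\bibitem[Dra]{Dra} R. Draper, \emph{Intersection theory in analytic geometry}, Math. Ann. \textbf{180} (1969).

\bibitem[Dri]{Dr} V. Drinfeld, \emph{On the Grinberg-Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004).

\bibitem[Fo]{Fo} F. Forstneri\v{c}, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. \textbf{11} (2007).

\bibitem[Fr]{Fr} K. Fredrickson, \emph{Mirror transitions and the Batyrev-Borisov construction}, arXiv:1212.5904.

\bibitem[GHK]{GHK} M. Gross, P. Hacking and S. Keel, \emph{Mirror symmetry for log Calabi-Yau surfaces I}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[GK]{GK} M. Grinberg and D. Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[GS]{GS} M. Gross and B. Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

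\bibitem[HX]{HX} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013).

\bibitem[IX]{IX} H. Iritani and J. Xiao, \emph{Extremal transition and quantum cohomology: examples of toric degeneration}, arXiv:1504.05013.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KL]{KL} A. Kanazawa and S.-C. Lau, \emph{Geometric transitions and SYZ mirror symmetry}, Pacific J. Math. \textbf{301} (2019).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KWY]{KWY} S. Keel, L. White and T. Y. Yu, \emph{Log Calabi-Yau mirror symmetry and non-archimedean disks}, arXiv:2411.04067.

\bibitem[KX]{KX} J. Koll\'ar and C. Xu, \emph{The dual complex of Calabi-Yau pairs}, Invent. Math. \textbf{205} (2016).

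\bibitem[KY]{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023).

\bibitem[Lau]{Lau} S.-C. Lau, \emph{Affine elliptic surfaces with type-A singularities and orbi-conifolds}, arXiv:1802.08891.

\bibitem[LLY]{LLY} T.-J. Lee, B. H. Lian and S.-T. Yau, \emph{Mirror symmetry for singular double cover Calabi-Yau varieties: quantum test}, arXiv:2510.05470.

\bibitem[LR]{LR} A.-M. Li and Y. Ruan, \emph{Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds}, Invent. Math. \textbf{145} (2001).

\bibitem[LWW]{LWW} S.-Y. Lee, C.-L. Wang and S.-S. Wang, \emph{Quantum extremal transitions and special L-values}, arXiv:2508.01374.

\bibitem[Ma]{Ma} A. Mavlyutov, \emph{Degenerations and mirror contractions of Calabi-Yau complete intersections via Batyrev-Borisov mirror symmetry}, arXiv:0910.0793.

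\bibitem[Mo]{Mo} D. Morrison, \emph{Through the looking glass}, Mirror symmetry III, Amer. Math. Soc., 1999; arXiv:alg-geom/9705028.

\bibitem[MS]{MS} R. Mi and M. Shoemaker, \emph{Extremal transitions via quantum Serre duality}, arXiv:2006.09907.

\bibitem[NX]{NX} J. Nicaise and C. Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. \textbf{138} (2016).

\bibitem[NXY]{NXY} J. Nicaise, C. Xu and T. Y. Yu, \emph{The non-archimedean SYZ fibration}, Compos. Math. \textbf{155} (2019).

\bibitem[Re]{Reid} M. Reid, \emph{The moduli space of 3-folds with $K=0$ may nevertheless be irreducible}, Math. Ann. \textbf{278} (1987).

\bibitem[St]{St} R. Stanley, \emph{$f$-vectors and $h$-vectors of simplicial posets}, J. Pure Appl. Algebra \textbf{71} (1991).

\end{thebibliography}

\end{document}
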